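\documentclass[11pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\CR}{\mathtt{cr}}
\newcommand{\CRP}{\mathtt{cr}^{+}}
\newcommand{\SQ}{\mathtt{ssqd}}
\newcommand{\len}{\mathtt{len}}
\newcommand{\cost}{\mathtt{cost}}
\newcommand{\eps}{\varepsilon}
\def\DEF#1{\textbf{\emph{#1}}}

\begin{document}

\title{Logarithmic Approximation for\\ Crossing Number Plus Squared Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm that draws any $n$-vertex graph $G$ with
$O\bigl((\CR(G)+\sum_v \deg(v)^2)\log n\bigr)$ crossings. The previous factor, even for bounded degree, was $\log^2 n$.
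In particular, the crossing number has an $O(\log n)$-approximation in regular graphs of any degree $d\ge 7$.
Our drawings are convex, and for convex drawings the bound is optimal.
\end{abstract}

\section{Introduction}

A \DEF{drawing} of a graph $G$ places the vertices at distinct points of the plane and joins the ends of each edge
by a simple arc that avoids the other vertices. A \DEF{crossing} consists of two edges and a point interior to both of their arcs.
The \DEF{crossing number} $\CR(G)$ is the least number of crossings in a drawing of $G$.
A drawing is \DEF{convex} if the vertices are in convex position and the edges are segments.
We write
\[
	\SQ(G)=\sum_{v\in V(G)}\deg(v)^2 \qquad\text{and}\qquad \CRP(G)=\CR(G)+\SQ(G).
\]
For $n$-vertex graphs of bounded degree without isolated vertices, $\CRP(G)=\Theta(\CR(G)+n)$.

We are concerned with the following problem, which is NP-hard by a theorem of Garey and Johnson~\cite{GJ}.
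\begin{quote}
	{\sc CrossingNumber}.\\
	\emph{Input:} A simple graph $G$ with $n$ vertices.\\
	\emph{Task:} Find a drawing of $G$ with as few crossings as possible.
\end{quote}
Cabello~\cite{Cab} proved that some constant ratio larger than $1$ cannot be achieved unless P$=$NP, even for cubic graphs.
He also pointed to the wide gap between this lower bound and the known algorithms.

The algorithms come in two families. The first one compares the output with $\CRP(G)$.
Using the framework of Bhatt and Leighton~\cite{BL}, Leighton and Rao~\cite{LR} drew graphs of bounded degree with
$O((\CR(G)+n)\log^4 n)$ crossings. Even, Guha and Schieber~\cite{EGS} lowered the factor to $\log^3 n$.
With the $O(\sqrt{\log n})$-approximation for balanced cuts that Arora, Rao and Vazirani~\cite{ARV} found in 2004, it becomes $\log^2 n$.
To our knowledge it has not been improved since.
The second family has no additive term, but much larger ratios~\cite{Chu,KS,CMT}.
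There Chuzhoy and Tan~\cite{CT} reach $2^{O((\log n)^{7/8}\log\log n)}\operatorname{poly}(\Delta)$ for maximum degree $\Delta$.

In this paper we compute, for every graph $G$ and in expected polynomial time, a convex drawing with
\[
	O(\CRP(G)\log n)
\]
crossings (Theorem~\ref{thm:main}). This is a true $O(\log n)$-approximation for {\sc CrossingNumber} whenever $\SQ(G)=O(\CR(G))$.
That condition holds for all regular graphs of degree at least $7$, for graphs of bounded degree with at least $(3+\eps)n$ edges,
and for cubic graphs of girth at least $7$. We do not remove the term $\SQ(G)$, so our guarantee is weak for graphs that are close to planar.

The factor $\log n$ is a natural limit for two separate reasons.
First, Shahrokhi, S\'ykora, Sz\'ekely and Vrt'o~\cite{SSSV} proved that convex drawings with $O(\CRP(G)\log n)$ crossings \emph{exist},
and that every convex drawing of the planar square grid has $\Omega(n\log n)$ crossings.
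Thus our algorithm matches the best existential bound, although it has no access to good separators or to a good drawing.
Second, a factor $o(\log n)$, with drawings of any kind, would beat the $\sqrt{\log n}$ of~\cite{ARV} on a basic gap problem about cuts (Theorem~\ref{thm:barrier}).

These two reasons account for the two logarithms of the previous bound.
A recursive drawing has $\log n$ levels, and at each level it pays the square of a cut that may be $\sqrt{\log n}$ times too large.
We show that these losses need not multiply.
When rounding the semidefinite relaxation loses a factor $\sqrt T$, the solution has balls of measure about $2^{-T}$.
The same solution can then be reused for about $T$ further levels, at a geometrically decreasing cost.

Paying for an expensive cut with a large drop in size is an idea of Seymour~\cite{Sey}.
Related ideas have removed logarithms for linear arrangement~\cite{RR} and for cutwidth~\cite{BKS,Anand}.
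In our setting the cost has to be charged to the crossings of an unknown optimal drawing,
and these may lie in a part of the graph where the size does not drop.
We therefore allow the recursion to abandon a solution and solve a new relaxation.
The right places to do so depend on the optimal drawing, but only $O(\log n)$ binary decisions concern any one vertex, and we can try them all.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Separators.}
We use the weighted edge separator theorem of Gazit and Miller~\cite{GM}:
if $H$ is planar and $\sigma$ is a probability measure on $V(H)$ with $\sigma(v)\le 1/2$ for all $v$,
then one can delete $O(\sqrt{\SQ(H)})$ edges so that each component has measure at most $2/3$.
The following consequence is standard; see Pach, Shahrokhi and Szegedy~\cite{PSS}.

\begin{lemma}
\label{le:sep}
	Let $H$ be any graph and $\sigma$ a probability measure on $V(H)$ with $\sigma(v)\le 1/2$ for all $v$.
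	There is a partition of $V(H)$ into parts of measure at most $2/3$ with $O(\sqrt{\CRP(H)})$ edges between different parts.
\end{lemma}
\begin{proof}
	Take an optimal drawing in which no three edges cross at one point, and turn each crossing into a vertex of degree $4$ and measure $0$.
	The squared degrees of this planar graph add up to $\SQ(H)+16\CR(H)$.
	Apply the separator theorem, and delete each edge of $H$ that contains a deleted edge.
\end{proof}

\paragraph{Distributing the optimum.}
From now on $G=(V,E)$ is the input graph. We may assume that it has no isolated vertices and that $n\ge2$.
Fix an optimal drawing of $G$ and assign each crossing to an endpoint of one of its two edges.
Let $\kappa(v)$ be $\deg(v)^2$ plus the number of crossings assigned to $v$, and let $\kappa(X)=\sum_{v\in X}\kappa(v)$. Then
\begin{equation}
\label{eq:kappa}
	\kappa(v)\ge 1,\qquad \kappa(V)=\CRP(G)\le n^4,\qquad \CRP(G[X])\le \kappa(X)\quad\text{for all }X\subseteq V.
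\end{equation}
The measure $\kappa$ is used only in the analysis.

\paragraph{Decomposition trees.}
A \DEF{partial decomposition tree} of $X\subseteq V$ is a rooted tree whose nodes are labeled by nonempty subsets of $X$.
The root is $X$, and each internal node has at most two children, which partition it. We identify nodes with their labels.
We drop the word partial when all leaves are singletons.

An edge is \DEF{cut at} a node $P$ if it joins the two children of $P$. Let $c(P)$ be the number of such edges; it is $0$ if $P$ has one child.
Let $b(P)$ be the number of edges of $G$ with exactly one endpoint in $P$. We define
\[
	\cost(\T)~=~\sum_{P\text{ internal node of }\T} c(P)\bigl(c(P)+b(P)\bigr).
\]
The next bound is the usual way of turning a recursive partition into a drawing~\cite{EGS,SSSV}.

\begin{lemma}
\label{le:draw}
	A decomposition tree $\T$ of $V$ yields a convex drawing of $G$ with at most $\cost(\T)$ crossings.
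\end{lemma}
\begin{proof}
	Place the vertices in convex position, in the left-to-right order of the leaves. Each node is an interval of this order.
	Suppose that the edges $e$ and $f$ cross, and that they are cut at $P_e$ and $P_f$. Their endpoints alternate, so $P_e$ and $P_f$ intersect.
	By symmetry we may assume that $P_f$ is $P_e$ or a descendant of it. One endpoint of $e$ lies between those of $f$, and hence in $P_f$.
	Therefore $e$ is cut at $P_f$ or has exactly one endpoint in $P_f$. The pair is counted in $c(P_f)(c(P_f)+b(P_f))$.
\end{proof}

\paragraph{Metrics.}
A \DEF{negative type metric} on $X$ is a function $d(u,v)=\|p(u)-p(v)\|^2$ that satisfies the triangle inequality,
where $p$ maps $X$ to a Euclidean space. Distinct points may be at distance $0$.
We use $B(x,r)$ for closed balls and, for $P\subseteq X$, we set $\len(P)=\sum_{uv\in E(G[P])}d(u,v)$.

Let $h\colon P\to\RR$ be $L$-Lipschitz with respect to $d$, and let $\alpha<\beta$.
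For a uniformly random $\tau\in[\alpha,\beta)$, the expected number of edges between the \DEF{inner part} $\{x\in P: h(x)\le\tau\}$
and the \DEF{outer part} $\{x\in P:h(x)>\tau\}$ is at most
\begin{equation}
\label{eq:sweep}
	L\cdot\len(P)/(\beta-\alpha).
\end{equation}
To \DEF{sweep} $h$ over $[\alpha,\beta)$ means to split $P$ at the best such threshold.

\paragraph{Notation.}
Logarithms are in base $2$. All constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, unless we say otherwise.
As is customary for semidefinite rounding, we describe the computations with real numbers and exact Gaussian samples.
We fix $\gamma=10^{-5}$.

\section{From Metrics to Cuts}
\label{sec:round}

We need a version of the rounding of~\cite{ARV} in which the number of points is replaced by a covering number at a constant scale.
Bounds of this kind are due to Chang, Naor and Ren~\cite{CNR}, who prove a much more general theorem.
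We give a direct proof of the case that we use. Like the exposition of~\cite{ARV} by Rothvoss~\cite{Rot},
it rests on the concentration of a Gaussian maximum over a small ball.
The precise tool is the Gaussian Poincar\'e inequality~\cite[Chapter~3]{BLM}:
an $\ell$-Lipschitz function of a standard Gaussian vector has variance at most $\ell^2$.

\begin{lemma}
\label{le:round}
	Let $d$ be a negative type metric on $Y\subseteq V$, let $\nu$ be a measure on $Y$, and let $r>0$ and $T\ge 1$.
	Suppose we are given $A,N\subseteq Y$ with $\nu(A)>0$ such that
	\begin{itemize}
		\item[(i)] $|N|\le 2^T$, and each point of $A$ is within distance $\gamma r$ of $N$;
		\item[(ii)] $\nu(A\cap B(x,r))\le \nu(A)/2$ for each $x\in A$.
	\end{itemize}
	Then in expected polynomial time we can split $Y$ into two parts, each of measure at least $\nu(A)/20$,
	with $O(\sqrt T\cdot\len(Y)/r)$ edges between them.
\end{lemma}
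\begin{proof}
	After scaling we have $r=1$. Let $L=\sqrt{12T/\gamma}$, let $g$ be a standard Gaussian vector, and define
	\[
		h(x)~=~\max_{y\in N}\,\bigl(\langle g,p(y)\rangle-L\,d(x,y)\bigr)\qquad (x\in Y).
	\]
	By the triangle inequality, $h$ is $L$-Lipschitz.

	Fix $x\in A$ and a point $y_0\in N$ with $d(x,y_0)\le\gamma$. Consider $y\in N$ with $t=d(x,y)>3\gamma$.
	If $y$ attains the maximum, then $\langle g,p(y)-p(y_0)\rangle\ge L(t-\gamma)$.
	The left side is a centered Gaussian of variance $d(y,y_0)\le t+\gamma\le 2(t-\gamma)$, so this has probability at most
	\[
		\exp\bigl(-L^2(t-\gamma)/4\bigr)~\le~\exp(-L^2\gamma/2)~=~e^{-6T}.
	\]
	Since $2^Te^{-6T}<0.005$, with probability at least $0.995$ we have $h(x)=\langle g,p(x)\rangle+\xi_x$, where
	\[
		\xi_x~=~\max_{y\in N\cap B(x,3\gamma)}\bigl(\langle g,p(y)-p(x)\rangle-L\,d(x,y)\bigr).
	\]
	As a function of $g$, the variable $\xi_x$ is $\sqrt{3\gamma}$-Lipschitz, and so its variance is at most $3\gamma$.
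	Let $m_x$ be its mean. By Chebyshev's inequality, $|\xi_x-m_x|>1/20$ has probability at most $1200\gamma=0.012$. Hence
	\[
		\Pr\bigl[\,|h(x)-\langle g,p(x)\rangle-m_x|>1/20\,\bigr]~\le~0.017 .
	\]

	Now let $x,x'\in A$ with $d(x,x')>1$. The variable $\langle g,p(x)-p(x')\rangle+m_x-m_{x'}$ is Gaussian with variance larger than $1$.
	Whatever its mean, it falls in $[-1/5,1/5]$ with probability less than $0.16$.
	It follows that $|h(x)-h(x')|\ge 1/10$ with probability at least $1-0.16-0.034>3/4$.

	Choose $x$ and $x'$ independently from $A$, proportionally to $\nu$, and let $f(g)$ be the probability that $|h(x)-h(x')|\ge 1/10$.
	By (ii), the mean of $f$ is at least $3/8$. Thus $f(g)\ge1/4$ with probability at least $1/6$.
	Let $\alpha$ be the smallest value with $\nu(A\cap\{h\le\alpha\})\ge\nu(A)/20$,
	and $\beta$ the largest value with $\nu(A\cap\{h\ge\beta\})\ge\nu(A)/20$.
	Both $h(x)$ and $h(x')$ lie in $[\alpha,\beta]$ with probability at least $0.81$. Therefore $f(g)\ge 1/4$ implies $\beta-\alpha\ge1/10$.

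	We sample $g$ until $\beta-\alpha\ge 1/10$ and then sweep $h$ over $[\alpha,\beta)$.
	Both parts have measure at least $\nu(A)/20$, and by~\eqref{eq:sweep} at most $10L\cdot\len(Y)$ edges join them.
\end{proof}

\section{From Cuts to Convex Drawings}
\label{sec:main}

Consider any $X\subseteq V$ with $|X|\ge2$. We solve one relaxation for $X$ and use it to build a partial decomposition tree $\T_X$.
We then show that some upper portion of $\T_X$ makes enough progress to pay for its own cost.

\paragraph{The relaxation.}
Let $\sigma_1$ be the uniform probability measure on $X$.
Call $X$ \DEF{spread} if $b(X)>0$ and no vertex of $X$ is incident to more than half of the edges that leave $X$.
If $X$ is spread, let $\sigma_2(v)$ be the fraction of those edges that are incident to $v$.
Otherwise let $\sigma_2=\sigma_1$; in this case $b(X)\le 2\max_{v\in X}\deg(v)\le2\sqrt{\kappa(X)}$.

We minimize $\len(X)$ over the negative type metrics $d$ on $X$ that satisfy
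\[
	d(u,v)\le 1\quad (u,v\in X),\qquad\qquad \sum_{v\in X}\sigma_j(v)\,d(u,v)\ge \frac13\quad (u\in X,\ j=1,2).
\]
This is a semidefinite program. It is strictly feasible, as is seen by giving distance $0.9$ to all pairs of distinct vertices.
Hence in polynomial time we can find a feasible $d$ whose value is within $1$ of the optimum. Let $\lambda=\len(X)+1$.

Apply Lemma~\ref{le:sep} to $G[X]$, once with $\sigma_1$ and once with $\sigma_2$, and take the common refinement of the two partitions.
Distance $0$ inside the parts and $1$ between parts is a feasible solution. By~\eqref{eq:kappa} we obtain
\begin{equation}
\label{eq:lambda}
	\lambda^2=O(\kappa(X)).
\end{equation}
If $Q\subseteq X$ has diameter at most $1/9$, the constraint at a point of $Q$ gives $1/3\le\sigma_j(Q)/9+1-\sigma_j(Q)$. That is,
\begin{equation}
\label{eq:small}
	\operatorname{diam}(Q)\le 1/9\quad\Longrightarrow\quad \sigma_1(Q)\le 3/4\ \text{ and }\ \sigma_2(Q)\le 3/4.
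\end{equation}

We also want to balance the lengths of the edges. Define the probability measures
\[
	\sigma_3(v)=\frac1\lambda\Bigl(\frac1{|X|}+\frac12\sum_{uv\in E(G[X])}d(u,v)\Bigr),\qquad\qquad
	\nu=\frac{\sigma_1+398\,\sigma_2+\sigma_3}{400}.
\]
(Balancing the outgoing edges along with the vertices goes back to~\cite{BL}.) For every $P\subseteq X$ we have
\begin{equation}
\label{eq:dom}
	|P|/|X|\le 400\,\nu(P),\qquad \len(P)\le 400\,\lambda\,\nu(P),\qquad \nu(P)\ge 0.995\,\sigma_2(P).
\end{equation}

\paragraph{The tree $\T_X$.}
Let
\[
	\Lambda=16/\gamma,\qquad r_i=\Lambda^{-i}/36,\qquad \delta=(8\Lambda^2)^{-2},
\]
so that $4\Lambda^2\sqrt\delta=1/2$. Balls are always taken in $X$.
Each node of $\T_X$ is \DEF{ordinary}, \DEF{special} or \DEF{terminal}. The root is ordinary, and the terminal nodes are the leaves.
The \DEF{level} $i(P)$ of an ordinary node $P$ is the integer $i\ge0$ with $\delta^{i+1}<\nu(P)\le\delta^i$.
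A special node gets the level of its parent.
An ordinary node $P$ of level $i$ is processed by the following rules, where empty children are omitted.

\begin{itemize}
	\item[(R1)] Suppose that $\nu(P\cap B(x,r_i))>\delta^{i+1}/8$ for some $x\in P$.
		Sweep $d(x,\cdot)$ over $[r_i,2r_i)$. The inner part is a terminal child and the outer part is an ordinary child.

	\item[(R2)] Otherwise, let $\rho=\gamma r_i/4=4r_{i+1}$ and
		\[
			W_t=\{x\in P:\ \nu(B(x,2\rho))\ge 2^{-t}\}.
		\]
		Let $T$ be the least integer $t\ge1$ with $\nu(W_t)\ge\nu(P)/2$, and let
		\[
			S=\{x\in P:\ \nu(B(x,\rho))>2^{1-T}\}.
		\]
		If $S=\emptyset$, put $Z=\emptyset$. If not, sweep $d(\cdot,S)$ over $[0,\rho)$ and let $Z$ be the inner part.
		The children of $P$ are $Z$ and $Y=P\setminus Z$. The child $Z$ is ordinary.
		The child $Y$ is ordinary if $\nu(Z)\ge\nu(P)/4$, and otherwise it is special, with \DEF{parameter} $T$.

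	\item[(R3)] If $Y$ is special, let $A=W_T\setminus Z$, and let $N$ be a maximal subset of $A$ whose pairwise distances exceed $4\rho$.
		Split $Y$ into two ordinary children using Lemma~\ref{le:round} with $r=r_i$.
\end{itemize}

Let us check that Lemma~\ref{le:round} applies in (R3).
The balls $B(y,2\rho)$, $y\in N$, are disjoint and have measure at least $2^{-T}$, so $|N|\le2^T$.
By maximality, $A$ is within distance $4\rho=\gamma r_i$ of $N$. This is (i).
Moreover $\nu(A)>\nu(P)/4>\delta^{i+1}/4$, and (R1) did not apply to $P$. This gives (ii).

\begin{lemma}
\label{le:tree}
	The tree $\T_X$ is built in expected polynomial time and has the following properties.
	\begin{itemize}
		\item[(a)] Each child of a special node $Y$ has measure at most $\frac{79}{80}\nu(Y)$.
		\item[(b)] Along a downward path the levels do not decrease, and each level occurs $O(1)$ times.
		\item[(c)] An ordinary node $P$ of level $i$ has $c(P)=O(\lambda\Lambda^i\nu(P))$.
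			A special node $Y$ of level $i$ and parameter $T$ has $c(Y)=O(\sqrt T\lambda\Lambda^i\nu(Y))$.
		\item[(d)] Each terminal node $Q$ has $\sigma_1(Q)\le3/4$ and $\sigma_2(Q)\le 3/4$.
		\item[(e)] If a terminal node $Q$ lies below a special node with parameter $T$, then $\log(|X|/|Q|)=\Omega(T)$.
	\end{itemize}
\end{lemma}
\begin{proof}
	In (R3) each child has measure at least $\nu(A)/20\ge\nu(P)/80\ge\nu(Y)/80$, which proves (a).

	In (R2) we have $\nu(Z)<\nu(P)/2$. Indeed, if $S\neq\emptyset$, then $T\ge2$.
	For each $z\in Z$ the ball $B(z,2\rho)$ contains $B(s,\rho)$ for some $s\in S$.
	Thus $Z\subseteq W_{T-1}$, and the claim follows from the choice of $T$.
	Inspecting the three rules, we now see that the measure drops by at least $\delta^{i+1}/80$
	from an ordinary node of level $i$ to the next ordinary node on any downward path.
	So a path has at most $80/\delta$ ordinary nodes of level $i$, and no more special ones. This proves (b).
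	As $\nu(v)\ge1/(400n)$ for all $v\in X$, the tree has depth $O(\log n)$, and the bound on the time follows.

	Item (c) follows from \eqref{eq:sweep}, Lemma~\ref{le:round} and~\eqref{eq:dom}.
	A terminal node has diameter at most $4r_0=1/9$, so (d) follows from~\eqref{eq:small}.

	For (e), let $Y$ be the special node, $P$ its parent and $i$ its level.
	Since (R1) does not apply to $P$, it does not apply to any subset of $P$ of level $i$.
	The parent of $Q$ therefore has level at least $i+1$, and $Q$ has diameter at most $4r_{i+1}=\rho$.
	Take $x\in Q$. As $x\in Y$ and $Y\cap S=\emptyset$, we have $\nu(Q)\le\nu(B(x,\rho))\le2^{1-T}$.
	By~\eqref{eq:dom} and (d), $|Q|/|X|\le\min\{800\cdot2^{-T},3/4\}$.
\end{proof}

\paragraph{Prunings.}
A \DEF{pruning} of $\T_X$ is obtained by selecting some special nodes, none below another, and deleting their proper descendants.
The selected nodes are the \DEF{stopped} leaves. All other leaves are terminal.
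Let $\PP$ be the pruning that stops at the topmost special nodes $Y$ satisfying
\begin{equation}
\label{eq:stop}
	\kappa(Y)~<~\tfrac14\,\kappa(X)\,\nu(Y)^{3/2}.
\end{equation}
The algorithm does not know $\PP$. The next three lemmas are about this pruning, and they hold for every outcome of the random choices.

For a node $P$ of $\PP$, we measure the progress made below $P$ by
\[
	\Gamma(P)~=~\sum_{Q}\kappa(Q)\log\frac{|X|}{|Q|},
\]
where $Q$ ranges over the terminal leaves of $\PP$ below $P$. We write $\Gamma$ for the value at the root.
Let $\hat c(P)$ be the largest sum of the values $c(\cdot)$ along a downward path of $\PP$ that starts at $P$; leaves contribute $0$.

\begin{lemma}
\label{le:energy}
	We have $\kappa(X)=O(\Gamma)$ and $\sum_{P}\hat c(P)^2=O(\Gamma)$, where the sum is over the internal nodes of $\PP$.
\end{lemma}
\begin{proof}
	The stopped leaves are disjoint, so by~\eqref{eq:stop} their total $\kappa$-measure is at most $\kappa(X)/4$.
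	The rest lies in terminal leaves, and Lemma~\ref{le:tree}(d) gives $\Gamma\ge\frac34\log(4/3)\,\kappa(X)$.

	We next show that
	\begin{equation}
	\label{eq:energy}
		\sum_{P}4^{i(P)}c(P)^2~=~O(\Gamma).
	\end{equation}
	By Lemma~\ref{le:tree}(b), each vertex lies in $O(1)$ nodes of level $i$. The values $\nu(P)^2$ of those nodes thus add up to $O(\delta^i)$.
	By Lemma~\ref{le:tree}(c) and~\eqref{eq:lambda}, the ordinary nodes contribute
	\[
		O(\lambda^2)\sum_{i\ge0}(4\Lambda^2\delta)^i~=~O(\kappa(X))~=~O(\Gamma).
	\]

	Consider an internal special node $Y$ with level $i$ and parameter $T$. It violates~\eqref{eq:stop}.
	The stopped leaves $Q$ below $Y$ satisfy~\eqref{eq:stop}, and $\nu(Q)\le\frac{79}{80}\nu(Y)$ by Lemma~\ref{le:tree}(a).
	Their total $\kappa$-measure is therefore at most
	\[
		\tfrac14\,\kappa(X)\sum_Q\nu(Q)^{3/2}~\le~\sqrt{79/80}\cdot\tfrac14\,\kappa(X)\,\nu(Y)^{3/2}.
	\]
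	Hence the terminal leaves below $Y$ have total $\kappa$-measure $\Omega(\kappa(X)\nu(Y)^{3/2})$.
	By Lemma~\ref{le:tree}(e),
	\[
		\Gamma(Y)~=~\Omega\bigl(T\,\kappa(X)\,\nu(Y)^{3/2}\bigr).
	\]
	Using Lemma~\ref{le:tree}(c), \eqref{eq:lambda} and $\nu(Y)\le\delta^i$, we get
	\[
		4^ic(Y)^2~=~O\bigl((4\Lambda^2)^i\,T\,\kappa(X)\,\nu(Y)^2\bigr)
		~=~O\bigl((4\Lambda^2\sqrt\delta)^i\,\Gamma(Y)\bigr)~=~O\bigl(2^{-i}\,\Gamma(Y)\bigr).
	\]
	Each leaf lies below $O(1)$ nodes of level $i$, so the special nodes of level $i$ contribute $O(2^{-i}\Gamma)$.
	This proves~\eqref{eq:energy}.

	Finally, apply the Cauchy--Schwarz inequality along the path that defines $\hat c(P)$.
	By Lemma~\ref{le:tree}(b), the values $4^{-i(P')}$ on this path add up to $O(4^{-i(P)})$. Thus
	\[
		\hat c(P)^2~\le~O\bigl(4^{-i(P)}\bigr)\sum_{P'}4^{i(P')}c(P')^2,
	\]
	where $P'$ ranges over $P$ and its internal descendants.
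	For a fixed $P'$, the values $4^{-i(P)}$ of $P'$ and its ancestors add up to $O(1)$.
	Summing over $P$ and using~\eqref{eq:energy} completes the proof.
\end{proof}

We can now show that $\PP$ pays for itself. For constants $a_1,a_2>0$ and nonempty $U\subseteq V$, define
\[
	\Phi(U)~=~a_1\,\kappa(U)\log|U|~+~b(U)^2~+~a_2\,b(U)\sqrt{\kappa(U)}.
\]

\begin{lemma}
\label{le:potential}
	There are absolute constants $a_1$ and $a_2$ such that
	\[
		\cost(\PP)+\sum_{Q\text{ leaf of }\PP}\Phi(Q)~\le~\Phi(X).
	\]
\end{lemma}
\begin{proof}
	Throughout the proof, $P$ ranges over the internal nodes and $Q$ over the leaves of $\PP$.
	The hidden constants do not depend on $a_1$ or $a_2$. Put $b=b(X)$ and $s=\sqrt{\kappa(X)}$.
	For each node $U$ write $b(U)=b_0(U)+b_1(U)$, where $b_0(U)$ counts the edges from $U$ to $V\setminus X$
	and $b_1(U)$ counts those from $U$ to $X\setminus U$.
	Let $\pi(Q)$ be the sum of $c(P)$ over the proper ancestors $P$ of $Q$. Then $b_1(Q)\le\pi(Q)\le\hat c(X)$ and
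	\begin{gather*}
		\sum_Q b_0(Q)=b,\qquad\qquad \sum_P c(P)b_0(P)=\sum_Q b_0(Q)\pi(Q),\\
		\sum_Q\kappa(Q)\log|Q|~\le~\kappa(X)\log|X|-\Gamma.
	\end{gather*}
	Expanding the definitions, we obtain
	\[
		\cost(\PP)+\sum_Q\Phi(Q)-\Phi(X)~\le~-a_1\Gamma+D_1+D_0,
	\]
	where
	\begin{align*}
		D_1~&=~\sum_P c(P)^2+\sum_P c(P)b_1(P)+\sum_Q b_1(Q)^2+a_2\sum_Q b_1(Q)\sqrt{\kappa(Q)},\\
		D_0~&=~\sum_Q b_0(Q)\Bigl[\,b_0(Q)-b+3\pi(Q)-a_2\bigl(s-\sqrt{\kappa(Q)}\bigr)\Bigr].
	\end{align*}

	We first bound $D_1$. An edge counted in $b_1(U)$ is cut at a proper ancestor of $U$.
	Fix an edge $e$, cut at $P$, and one of its endpoints $v$. The nodes below $P$ that contain $v$ form a path.
	So the pair $(e,v)$ contributes at most $\hat c(P)$ to the second sum of $D_1$, and that sum is at most $2\sum_P c(P)\hat c(P)$.
	Similarly, if $Q$ is the leaf that contains $v$, at most $\hat c(P)$ of the edges counted in $b_1(Q)$ are cut at $P$ or below.
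	Charging each pair of such edges to the one that is cut higher gives $\sum_Q b_1(Q)^2\le4\sum_P c(P)\hat c(P)$.
	We also have $c(P)\le\hat c(P)$ and $2b_1(Q)\sqrt{\kappa(Q)}\le b_1(Q)^2+\kappa(Q)$.
	Lemma~\ref{le:energy} now gives $D_1=O((1+a_2)\Gamma)$.

	We turn to $D_0$. Note that $s^2$ and $\hat c(X)^2$ are $O(\Gamma)$ by Lemma~\ref{le:energy}.
	If $X$ is not spread, then $b\le2s$, and $D_0\le3b\,\hat c(X)=O(\Gamma)$.
	So assume that $X$ is spread, which means that $b_0(Q)=\sigma_2(Q)\,b$.
	For a leaf with $\sigma_2(Q)\le0.995$ the bracket is at most $3\hat c(X)-b/200$. Together, these leaves contribute at most
	\[
		b\cdot\max\{0,\ 3\hat c(X)-b/200\}~\le~450\,\hat c(X)^2~=~O(\Gamma).
	\]
	Suppose that a leaf $Q$ has $\sigma_2(Q)>0.995$. By Lemma~\ref{le:tree}(d) it is stopped, and so $\sqrt{\kappa(Q)}\le s/2$.
	By~\eqref{eq:dom} we have $\nu(Q)>0.99>79/80$, so all its proper ancestors are ordinary by Lemma~\ref{le:tree}(a).
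	Lemma~\ref{le:tree}(b,c) and~\eqref{eq:lambda} then give
	\[
		\pi(Q)~\le~O(\lambda)\sum_{i\ge0}(\Lambda\delta)^i~\le~C_0\,s
	\]
	for an absolute constant $C_0$. We choose $a_2=6C_0$, which makes the bracket of $Q$ nonpositive.

	With this choice $D_1+D_0=O(\Gamma)$ in all cases, and it only remains to take $a_1$ large enough.
\end{proof}

The next lemma bounds the number of decisions needed to describe $\PP$.
For a node $Q$ of $\T_X$, let $j(Q)$ be the number of its special proper ancestors.
For nonempty $U\subseteq V$, let $R(U)=\log|U|+\log\kappa(U)\ge0$.

\begin{lemma}
\label{le:depth}
	Each leaf $Q$ of $\PP$ is a proper subset of $X$ and satisfies $j(Q)+1\le C_1\bigl(R(X)-R(Q)\bigr)$, where $C_1$ is an absolute constant.
\end{lemma}
\begin{proof}
	A terminal leaf has $|Q|\le\frac34|X|$ and a stopped leaf has $\kappa(Q)\le\frac14\kappa(X)$.
	In both cases $Q\ne X$ and $R(X)-R(Q)\ge\log(4/3)$.
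	Furthermore, $|Q|/|X|\le400\,(79/80)^{j(Q)}$ by~\eqref{eq:dom} and Lemma~\ref{le:tree}(a).
	Thus also $R(X)-R(Q)\ge j(Q)\log(80/79)-\log400$. The two bounds together imply the claim.
\end{proof}

\begin{theorem}
\label{thm:main}
	There is a randomized algorithm that, given a graph $G$ with $n$ vertices, runs in expected polynomial time and
	always returns a convex drawing of $G$ with
	\[
		O\bigl((\CR(G)+\SQ(G))\log n\bigr)
	\]
	crossings.
\end{theorem}
\begin{proof}
	The following procedure returns a decomposition tree of $X$. Its second argument is an integer.
	\begin{quote}
		{\sc Decompose}$(X,k)$.\\
		1. If $|X|=1$ or $k\le0$, return any decomposition tree of $X$.\\
		2. Build $\T_X$.\\
		3. For each special or terminal node $Q$ of $\T_X$, let $\T'_Q$ be the output of {\sc Decompose}$(Q,\,k-j(Q)-1)$.\\
		4. Among the trees obtained from a pruning of $\T_X$ by attaching $\T'_Q$ at each leaf $Q$, return one of minimum cost.
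	\end{quote}
	The cost is a sum over the nodes, and each term depends only on the node and its children.
	Step~4 is therefore a bottom-up computation, in which each special node takes the cheaper of its two options.

	We claim that the output has cost at most $\Phi(X)$ whenever $k\ge C_1R(X)$. The proof is by induction on $|X|$.
	For $|X|=1$ the cost is $0$. For $|X|\ge2$ we have $k>0$, and $\PP$ is one of the prunings considered in step~4.
	By Lemma~\ref{le:depth}, each leaf $Q$ of $\PP$ is smaller than $X$ and has $k-j(Q)-1\ge C_1R(Q)$.
	By induction $\cost(\T'_Q)\le\Phi(Q)$, and the claim follows from Lemma~\ref{le:potential}.

	By~\eqref{eq:kappa} we have $R(V)\le5\log n$. We call {\sc Decompose}$(V,k_0)$ with $k_0=\lceil5C_1\log n\rceil$.
	Since $b(V)=0$, the output has cost at most $\Phi(V)=a_1\CRP(G)\log n$. Lemma~\ref{le:draw} turns it into the desired drawing.

	It remains to bound the running time. Fix a vertex $v$.
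	Let $M(k)$ be the largest number of calls that reach step~2 with a set containing $v$, within a call with second argument $k$.
	The special and terminal nodes of $\T_X$ that contain $v$ lie on one path, and so they have distinct values of $j(\cdot)$.
	Thus $M(k)\le1+M(k-1)+\dots+M(1)$, which gives $M(k)\le2^{k-1}$ for $k\ge1$.
	In total at most $n2^{k_0}=n^{O(1)}$ calls reach step~2, and each of them does expected polynomial work of its own.
\end{proof}

The term $\SQ(G)$ disappears as soon as the graph has somewhat more edges than a planar graph can have, provided that the degrees are not too uneven.

\begin{corollary}
\label{cor:ratio}
	Fix $\eps,C>0$. {\sc CrossingNumber} has a randomized $O(\log n)$-approximation algorithm, with a constant that depends on $\eps$ and $C$, on the following graphs:
	\begin{itemize}
		\item[(a)] graphs with $m\ge(3+\eps)n$ edges and maximum degree at most $C(m/n)^2$, and in particular $d$-regular graphs for all $d\ge7$;
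		\item[(b)] cubic graphs of girth at least $7$.
	\end{itemize}
	The same holds for the rectilinear and the convex crossing numbers, and in case (b) for the minor crossing number.
\end{corollary}
\begin{proof}
	It suffices to check that $\SQ(G)=O(\CR(G))$. In case (a), $\SQ(G)\le2Cm^3/n^2$.
	If $m\ge4n$, the crossing lemma~\cite{ACNS,Lei} gives $\CR(G)\ge m^3/(64n^2)$.
	If $m<4n$, Euler's formula gives $\CR(G)\ge\eps n\ge\eps m^3/(64n^2)$.
	In case (b), a planar subgraph has at most $7n/5$ edges, so $\CR(G)\ge n/10$, while $\SQ(G)=9n$.

	The rectilinear and the convex crossing numbers are at least $\CR(G)$, and our drawing is feasible for both.
	Hlin\v{e}n\'y~\cite{Hli} observed that the minor crossing number of a cubic graph equals its crossing number.
\end{proof}

\section{From Cutwidth to Crossing Number}
\label{sec:barrier}

The example of the grid shows that convex drawings cannot improve on Theorem~\ref{thm:main}.
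We now show that an improvement by any other method would have consequences for cut problems.

Let $H$ be a graph with $n\ge2$ vertices. Its \DEF{cutwidth} $w(H)$ is the least $w$ for which the vertices can be ordered
so that at most $w$ edges leave each prefix. Let $W(H)$ be the minimum size of a cut with at least $n/10$ vertices on each side.
The Cartesian product $H\square H$ has vertex set $V(H)^2$, and a copy of $H$ in each row and in each column.

\begin{lemma}
\label{le:product}
	We have $\Omega\bigl(n^2W(H)^2\bigr)\le\CRP(H\square H)\le24\,n^2w(H)^2$.
\end{lemma}
\begin{proof}
	Let $w=w(H)$. Place the vertices at the centers of the cells of an $n\times n$ board, using an optimal order of $V(H)$ in both coordinates.
	Route each edge along its row or column, with a single segment in each cell that it meets, and with bends at generic points of the sides of the cells.
	Each cell meets at most $4w$ edges, so it contains at most $8w^2$ crossings. All degrees are at most $4w$. This gives the upper bound.

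	For the lower bound, apply Lemma~\ref{le:sep} to the uniform measure and group the parts.
	We get a set $S$, with between $1/3$ and $2/3$ of the vertices, that is left by $O(\sqrt{\CRP(H\square H)})$ edges.
	Call a row or column \emph{mixed} if it has at least $n/10$ vertices in $S$ and at least $n/10$ outside $S$.
	Each mixed line contains at least $W(H)$ edges that leave $S$. It is thus enough to show that there are at least $n/100$ mixed lines.

	Suppose not. Let $a$ be the fraction of rows with more than $9n/10$ vertices in $S$,
	and let $a'$ be the fraction of columns with more than $9n/10$ vertices outside $S$.
	Then $1/3\le a+0.01+0.1$, so $a>0.22$, and likewise $a'>0.22$.
	These rows and columns meet in $aa'n^2$ vertices. At most $an^2/10$ of them are outside $S$, and at most $a'n^2/10$ are in $S$.
	Hence $10\le1/a+1/a'<9.1$, a contradiction.
\end{proof}

\begin{theorem}
\label{thm:barrier}
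	There is a constant $C_2$ with the following property.
	Suppose that a polynomial-time algorithm draws every $N$-vertex graph $G$ with at most $f(N)\cdot\CRP(G)$ crossings, where $f\ge1$.
	Then, given an $n$-vertex graph $H$ and an integer $w\ge1$, we can distinguish in polynomial time between
	\[
		w(H)\le w\qquad\text{and}\qquad W(H)\ge C_2\sqrt{f(n^2)}\cdot w.
	\]
\end{theorem}
\begin{proof}
	Draw $G=H\square H$ and add $\SQ(G)$ to the number of crossings. The result lies between $\CRP(G)$ and $2f(n^2)\CRP(G)$.
	By Lemma~\ref{le:product} it is at most $48f(n^2)n^2w^2$ in the first case. If $C_2$ is large enough, it exceeds this value in the second case.
\end{proof}

The smallest gap for which we know how to solve this problem is of order $\sqrt{\log n}$, through the algorithm of~\cite{ARV}.
A factor $o(\log n)$ in Theorem~\ref{thm:main} would solve it with a gap of $o(\sqrt{\log n})$.
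Bonnet~\cite{Bon} recently showed that the problem is NP-hard for every constant gap.

\section{Conclusions}

The main question left open is whether the additive term can be removed, that is,
whether {\sc CrossingNumber} has an $O(\log n)$-approximation on all graphs of bounded degree.
Convex drawings cannot achieve this, since they are far from optimal already for planar grids.
One would need to keep the order of the edges of a cut whenever the cut runs through a planar part of the graph.

The exponent in our running time is a very large constant. It comes from trying both options at each special node,
which is how we cope with not knowing $\kappa$. It would be interesting to have a computable rule that replaces~\eqref{eq:stop}.
Randomness is used only in Lemma~\ref{le:round}, so a deterministic version of that lemma would make the whole algorithm deterministic.

\end{document}
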